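\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ht}{\widetilde H}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\Ih}{\widehat{\mathcal I}}
\newcommand{\wt}{\mathbin{\widehat\otimes}}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\la}{\mathrm{la}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
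\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sen}{Sen}
\DeclareMathOperator{\Frob}{Frob}

\title{Infinitesimal characters in all degrees of completed cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dospinescu, Pa\v{s}k\={u}nas and Schraen conjectured that the locally analytic vectors of a Hecke eigenspace in completed cohomology have the infinitesimal character predicted by Sen theory. We prove this for $\GL_n$ over CM and totally real fields, for all primes, degrees and Hecke eigenvalues, from the same automorphic input that is used to construct the Galois representations. For Shimura varieties of any type, under the usual condition on the centre, we deduce the conjecture from the existence of Galois representations with the expected weights for classical cusp forms.
\end{abstract}
\maketitle

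\section{Introduction}

By Wigner's lemma, an automorphic representation which contributes to the cohomology of an arithmetic group has the infinitesimal character of the dual of the coefficient system. This holds in every degree, for Eisenstein and cuspidal classes alike, and Langlands reciprocity predicts that the character can be read off from Hodge--Tate weights. Dospinescu, Pa\v{s}k\={u}nas and Schraen \cite{DPS} conjectured an equally uniform statement for completed cohomology. They proved it in situations where the localised cohomology lives in a single degree. In this paper we remove that restriction for Shimura varieties and for $\GL_n$.

\subsection{Quick overview}
The argument has three parts. First, on a Shimura variety, an analytic relation between Hecke operators and the centre of the enveloping algebra which holds on classical cusp forms holds on all cohomology with locally analytic coefficients (Theorem \ref{shimura}). Second, such relations pass from a reductive group to its Levi subgroups, with no nilpotent error (Proposition \ref{levi}). Third, Galois representations supply enough relations to determine the infinitesimal character (section \ref{global}).

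\subsection{The conjecture and earlier work}
Fix a prime $p$, an isomorphism $\Qpb\cong\mathbb C$, and a finite extension $L\subset\Qpb$ of $\Q_p$ with ring of integers $\OO$. We enlarge $L$ when convenient. Let $G$ be a connected reductive group over $\Q$ with centre $Z$. Let $A$ be the maximal split torus of $Z$, and let $Z(\g)$ be the centre of the enveloping algebra of $\g=\operatorname{Lie}G_L$. Fix a tame level $K^p$, hyperspecial outside a finite set $S\ni p$, and let $\TT$ be the abstract spherical Hecke algebra over $\OO$ outside $S$. For $K\subset G(\Q_p)$ compact open and $K_\infty\subset G(\R)$ maximal compact, put
\[
Y_K=G(\Q)\backslash G(\A)/Z(\R)^\circ K_\infty^\circ K^pK,\qquad
\Ht^i=\Bigl(\varprojlim_r\varinjlim_K H^i(Y_K,\OO/p^r)\Bigr)[1/p].
\]
For an $\OO$-algebra homomorphism $x:\TT\to\OO$, let $\Ht^i[x]$ be the eigenspace. The paper \cite{DPS} attaches a character $\zeta^C_\rho$ of $Z(\g)$ to a Galois representation $\rho$ with values in the $C$-group, by means of its Sen operator. It also says what it means for $\rho$ to be associated with $x$ \cite[\S9.13]{DPS}.

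\begin{conj}[{\cite[Conj.~1.3]{DPS}}]\label{conj}
If $\rho$ is associated with $x$, then $Z(\g)$ acts on $\Ht^i[x]^{\la}$ through $\zeta^C_\rho$ for every $i$.
\end{conj}

The main theorem \cite[Thm.~1.4]{DPS} treats maximal ideals $\mathfrak m$ which are weakly non-Eisenstein, meaning that the localised mod $p$ cohomology is concentrated in one degree. It also assumes that the completed Hecke algebra is noetherian and carries a family of Galois representations with the expected classical specialisations. Pa\v{s}k\={u}nas and Quast \cite{PQ} replaced the family by a pseudocharacter. Pan \cite{Pan1} gave a geometric proof for modular curves.

The closest result to ours is due to Ivan\v{c}i\'c and McDonald \cite{IM}. They prove the conjecture for $\GL_n$ over a CM field $F$ containing an imaginary quadratic field, under three hypotheses: the $p$-adic places of the maximal totally real subfield $F^+$ split in $F$, the ideal $\mathfrak m$ is non-Eisenstein, and $\mathfrak m$ is decomposed generic. For the related problem of local-global compatibility at $p$ for classical automorphic representations, see \cite{AHTW}.

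\subsection{Global results}
Let $G=\Res_{F/\Q}\GL_n$. For $\tau:F\to L$, let $\Delta_\tau(X)\in Z(\g)[X]$ be the polynomial which acts by $\prod_{j=1}^n(X-a_{\tau,j}+j-1)$ on the algebraic representation of highest weight $(a_{\tau,1}\ge\dots\ge a_{\tau,n})_\tau$. The coefficients of the $\Delta_\tau$ generate $Z(\g)$. Write $\Sen_\tau(\rho)$ for the characteristic polynomial of the Sen operator of $\rho$ at $\tau$. Frobenius elements are geometric, and the cyclotomic character has weight $1$.

\begin{thm}\label{mainGL}
Let $F$ be a CM field containing an imaginary quadratic field or, granting the endoscopic classification of \cite{Art,Mok}, any CM or totally real field. Let $G=\Res_{F/\Q}\GL_n$ and $x:\TT\to\OO$. Let $\rho:\Gal_{F,S}\to\GL_n(\Qpb)$ be a continuous representation with
\[
\det(X-\rho(\Frob_v))=\sum_{j=0}^n(-1)^jq_v^{j(j-1)/2}x(T_{v,j})X^{n-j}\qquad(v\nmid S).
\]
Then $\Delta_\tau(X)$ acts on $\Ht^i[x]^{\la}$ as $\Sen_\tau(\rho)(X)$, for all $i$ and $\tau$.
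\end{thm}

In the dictionary of \cite[\S4.7]{DPS}, this is the whole of Conjecture \ref{conj} for these groups. There is no condition on $p$ or on $x$; in particular $\rho$ may be reducible. The representations $\rho$ were constructed by Scholze \cite{Sch2}, whose work uses the endoscopic classification for the same fields. The precise input we need is stated in section \ref{classical}.

We say that $G$ is \emph{of Hermitian type} if $G^{\mathrm{ad}}$ admits a Shimura datum and, as in \cite[Thm.~1.4]{DPS}, $Z(\R)/A(\R)$ is compact. The datum need not be of abelian type. Let $\mathcal A$ be the set of cuspidal automorphic representations $\pi$ of $G(\A)$ such that $\pi^{K^p}\neq0$ and $\pi_\infty$ is a discrete series, up to twist, with the infinitesimal character of an algebraic representation. Write $\chi_\pi$ for this character and $x_\pi:\TT\to\overline{\Z}_p$ for the Hecke eigenvalues. Let $\mathcal A_x\subset\mathcal A$ consist of those $\pi$ for which $x_\pi$ and $x$ have the same reduction.

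\begin{thm}\label{mainSh}
Let $G$ be of Hermitian type and let $x:\TT\to\OO$. Assume, as predicted in \cite{BG}, that every $\pi\in\mathcal A_x$ has an associated Galois representation $\rho_\pi$ with $\zeta^C_{\rho_\pi}=\chi_\pi$. Then $Z(\g)$ acts on $\bigoplus_i\Ht^i[x]^{\la}$ through a single character. This character is $\zeta^C_\rho$ for any $\rho$ associated with $x$. The same holds with compact supports.
\end{thm}

For these groups, therefore, neither the weakly non-Eisenstein hypothesis nor the noetherian hypothesis is needed, and only individual classical Galois representations are required. Corollary \ref{corclass} gives the resulting statement for symplectic and unitary groups.

\subsection{Analytic continuation from cusp forms}
Let $\HH=\TT\otimes_\OO Z(\g)$. This ring acts on $\Ht^{i,\la}$, and each $\pi\in\mathcal A$ defines a character $\delta\mapsto\delta(\pi)$ of it. We call a sequence $(\delta_k)$ in $\HH$ \emph{analytic} if it converges, locally uniformly on each residue class, as a function of finitely many Hecke operators (Definition \ref{defan}).

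\begin{thm}\label{maincont}
Let $G$ be of Hermitian type and let $(\delta_k)$ be an analytic sequence with $\delta_k(\pi)\to0$ for all $\pi\in\mathcal A$. Then $\delta_kv\to0$ weakly in $\Ht^i$, for all $i$ and all $v\in\Ht^{i,\la}$.
\end{thm}

Classical vectors are not dense in $\Ht^i$ in general, so we argue locally over the flag variety, with coefficients in a Banach algebra $\DD$ of distributions. Over a standard affinoid, the cohomology of $\DD$ vanishes below the middle degree by the geometric Sen theory of Pan and Rodr\'iguez Camargo \cite{Pan1,RC1,RC2}. It vanishes above the middle degree by a form of Artin vanishing. The remaining group embeds in a product of spaces of cuspidal sections of classical weight. We approximate these sections by cusp forms, using Scholze's method of fake Hasse invariants \cite{Sch2} together with Pan's observation \cite{Pan2} that this method makes the Hecke action analytic.

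The usual passage to $\GL_n$ through the boundary introduces a nilpotent ideal, which would give only a generalised infinitesimal character. In the setting of Galois representations, this ideal was removed in \cite{CGH} for non-Eisenstein $\mathfrak m$ and totally split $p$. We show instead that the cohomology of a Levi subgroup injects into the compactly supported cohomology of $G$, a retraction being given by a modular symbol. Intersecting Levi cycles with unipotent cycles is an idea of Ash and Borel \cite{AB}. The last step is a twisting argument, as in \cite{Sch2,IM}.

\subsection{Beyond Hermitian groups}
We do not prove Conjecture \ref{conj} for every $G$. The method needs $G$ to be of Hermitian type or a Levi subgroup of such a group. In particular it says nothing about $\GL_n$ over fields that are neither CM nor totally real.

\subsection{Overview of sections}
Section \ref{coeff} sets up the formalism. Section \ref{secsh} treats Shimura varieties and proves Theorem \ref{maincont}. Section \ref{seclevi} treats Levi subgroups. Theorems \ref{mainSh} and \ref{mainGL} are proved in section \ref{global}.

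\section{Hecke operators and analytic coefficients}\label{coeff}

\subsection{Analytic sequences}

\begin{defi}\label{defan}
A sequence $(t_k)$ in $\TT[1/p]$ is analytic if it lies in $\TT_0[1/p]$ for a finitely generated $\OO$-subalgebra $\TT_0\subset\TT$ and, for every ideal $I\subset\TT_0$ of finite index and every $r$, we have $t_k-t_{k'}\in p^r\TT_0[I/p]$ for all large $k,k'$. A sequence in $\HH$ is analytic if it is a finite sum of sequences $(t_k\otimes z)$ with $(t_k)$ analytic and $z\in Z(\g)$.
\end{defi}

We may enlarge $\TT_0$, and we always take it to be generated by double cosets. Analytic sequences form an $L$-algebra. For $t\in\TT$ the sequence $(t^{k!})$ is analytic, since the rings $\TT_0/I^r$ are finite.

An action of $\TT_0$ on a normed space by operators of norm $\le1$ will be called \emph{tame} if the ideal of elements of norm $\le|p|$ has finite index; compare \cite{Pan2}. In that case analytic sequences in $\TT_0[1/p]$ are Cauchy for the operator norm. To prove tameness it suffices to find, for each generator $t$, a monic $f\in\Z[X]$ with $\|f(t)\|<1$.

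Let $\delta\mapsto\check\delta$ be the involution of $\HH$ given by inversion of double cosets and by the antipode of the enveloping algebra. It preserves analytic sequences, and $\check\delta(\pi)=\delta(\pi^\vee)$.

\subsection{Analytic coefficients}
An \emph{analytic representation} of $K$ is an $L$-Banach representation $W$, with an action of $\g$ by bounded operators, such that an open subgroup of $K$ acts through $\exp\circ\log$. The dual $W'$ is again analytic.

Fix a Chevalley lattice $\g^+\subset\g$. For $m\ge2$ let $\DD_m^+$ be the $p$-adic completion of $U(p^m\g^+)$, and put $\DD_m=\DD_m(\g)=\DD_m^+[1/p]$. We use the same notation for subalgebras of $\g$. If $K\subset\exp(p^{m+2}\g^+)$, then $\exp\circ\log$ is a homomorphism $K\to1+p\DD_m^+$. Every analytic representation is a Banach $\DD_m$-module for large $m$, and a small enough $K$ acts on it through $\DD_m$.

We always take $K$ small enough to be neat. We consider only those $W$ on which $\Lambda=Z(\Q)\cap Z(\R)^\circ K_\infty^\circ K^pK$ acts trivially; this group is trivial if $Z(\R)/A(\R)$ is compact. Then $W$ defines a local system on $Y_K$. A triangulation of the Borel--Serre compactification computes $H^*(Y_K,W)$ and $H_c^*(Y_K,W)$ by bounded complexes of finite powers of $W$. This gives these groups a topology, which need not be Hausdorff. Pullbacks, transfers, Hecke operators and Poincar\'e duality are given on such complexes by matrices over $\Z[K]$, so they are continuous. We let $\HH$ act on cohomology, with $z\in Z(\g)$ acting through the endomorphism $\check z$ of $W$.

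\begin{defi}
A sequence $(\delta_k)$ in $\HH$ is null on $H^*(Y)$ if $\ell(\delta_k\xi)\to0$ for all small $K$, all analytic $W$, all $\xi\in H^*(Y_K,W)$ and all continuous linear forms $\ell$. We define in the same way what it means to be null on $H_c^*(Y)$.
\end{defi}

By transfer, when checking this condition for a given $W$ we may shrink $K$.

\begin{lem}\label{formal}
\textup{(i)} If $(\delta_k)$ is null on $H^*_c(Y)$, then $(\check\delta_k)$ is null on $H^*(Y)$.

\textup{(ii)} If $(\delta_k)$ is null on $H^*(Y)$, then $\delta_kv\to0$ weakly in $\Ht^i$ for all $v\in\Ht^{i,\la}$. The same holds with compact supports.
\end{lem}

\begin{proof}
(i) By Hahn--Banach, a continuous linear form on $H^i(Y_K,W)$ is given by a class in $H_i(Y_K,W')$. The symmetric space has a $G(\R)$-invariant orientation, so this group is $H_c^{\dim Y_K-i}(Y_K,W')$. Under the pairing, $\check\delta$ is adjoint to $\delta$.

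(ii) We have $\Ht^i=H^i(Y_K,\mathcal C(K/\overline\Lambda,L))$. Here left translation defines the local system and right translation gives the action of $K$; see \cite[\S9.2]{DPS}. Taking locally analytic vectors is exact on admissible Banach representations \cite[Thm.~7.1]{ST}. So $v$ comes from $H^i(Y_K,W)$, where $W$ is the Banach space of locally analytic functions of some fixed radius. The map $H^i(Y_K,W)\to\Ht^i$ is continuous. It is $\HH$-equivariant, because left differentiation by $\check z$ equals right differentiation by $z$ when $z$ is central.
\end{proof}

\section{Shimura varieties}\label{secsh}

In this section $G$ is of Hermitian type. By Lemma \ref{formal}, Theorem \ref{maincont} follows from the next result.

\begin{thm}\label{shimura}
An analytic sequence $(\delta_k)$ with $\delta_k(\pi)\to0$ for all $\pi\in\mathcal A$ is null on $H_c^*(Y)$ and on $H^*(Y)$.
\end{thm}

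We fix such a sequence and a corresponding $\TT_0$. We also fix $m\ge2$ and a small $K\subset\exp(p^{m+2}\g^+)$. Put $\DD=\DD_m$ and $C=\mathbb C_p$.

\subsection{The Hodge--Tate period map}
The group $G'=G^{\mathrm{ad}}\times G/G^{\mathrm{der}}$ has Lie algebra $\g$ and carries a Shimura datum. The space $Y=Y_K$ is a variety over $\overline\Q$, finite \'etale over a Shimura variety of $G'$, and the structures below are pulled back from there. Let $d=\dim Y$. Let $X^*$ be the minimal compactification, and let $X$ be a smooth projective toroidal compactification whose boundary $D$ has simple normal crossings. The bundle $\omega=\Omega_X^d(\log D)$ is the pullback of an ample bundle on $X^*$ \cite[Prop.~3.4]{Mum}. We view these varieties as adic spaces over $C$ and ignore Tate twists. Let $X_\infty\to X$ be the pro-Kummer-\'etale $K$-torsor extending the tower $Y_\infty\to Y$.

Let $\mathcal G$ be the split model of $G'$ with Lie algebra $\g^+$, and let $\Fl=\mathcal G/Q$ be the flag variety attached to the Hodge cocharacter. The nilradical $\mathfrak u$ of $\operatorname{Lie}Q$ is abelian of dimension $d$. Its conjugates form a subbundle $\mathfrak u^0\subset\g\otimes\OO_{\Fl}$. We use the following results of \cite{DLLZ} and \cite[\S\S4--5]{RC2}.
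\begin{enumerate}
\item[(a)] There is a $K$-equivariant map $\pi_{\mathrm{HT}}:X_\infty\to\Fl$. On $Y_\infty$ it is invariant under the Hecke correspondences away from $p$. Thus $K$-equivariant sheaves on $\Fl$ pull back to $\Oh$-modules on the pro-Kummer-\'etale site of $X$.
\item[(b)] Let $W$ be an irreducible algebraic representation of $G'$. The pullback of the bundle of $\mathfrak u^0$-coinvariants of $W$ is $\mathcal E_W\otimes\Oh$, where $\mathcal E_W$ is the canonical extension of the smallest nonzero step of the Hodge filtration on $W_{\mathrm{dR}}$. The pullback of $(\mathfrak u^0)^\vee$ is $\Omega^1_X(\log D)\otimes\Oh$. These identifications respect Hecke correspondences.
\item[(c)] If $W$ is an analytic representation, the geometric Sen operator of $W\wt\Oh$ is given by the action of $\mathfrak u^0$.
\end{enumerate}

Integral structures on $\Fl$ give $K$-invariant metrics on $\mathcal E_W$ and $\omega$, and we write $|\phi|$ for the supremum norm of a section. Over $Y$, a section is a $K$-equivariant function on $Y_\infty$, and a double coset $t$ acts by a finite sum
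\begin{equation}\label{hecke}
(t\phi)(y)=\sum_a\phi(y_a),\qquad \pi_{\mathrm{HT}}(y_a)=\pi_{\mathrm{HT}}(y).
\end{equation}
So Hecke operators have norm $\le1$ and commute with multiplication by sections coming from $\Fl$.

The Weyl translates of the big cell cover $\Fl$ over $\OO$. Each is the nonvanishing locus of an integral section $s_w$ of $\det(\mathfrak u^0)^\vee$. We regard $s_w$ as a section of $\omega$ on $X_\infty$, and $K$ fixes it modulo $p$. The loci $|s_w|=1$ therefore descend to a finite open cover $\{V_w\}$ of $X$. For a nonempty set $J$ of indices, put $V_J=\bigcap_{w\in J}V_w$.

The affinoids $V'=\operatorname{Spa}A_0\subset X$ admitting a toric chart adapted to $D$ form a basis of the topology. Extracting $p^r$-th roots of the coordinates gives rings $A_r$ and a perfectoid cover $V'_\infty=\operatorname{Spa}A_\infty$ with group $\Gamma\cong\Z_p^d$; roots of order prime to $p$ play no role. Let $I_\infty\subset A_\infty$ be the ideal of functions vanishing on $D$. Both $A_\infty$ and $I_\infty$ are completed direct sums of their $p^r\Gamma$-eigenspaces, and each eigenspace is free of rank one over $A_r$.

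\subsection{Fake Hasse invariants}
In the Hodge type case, sections of the following kind were constructed by Scholze \cite{Sch2}. In general we obtain them from a theorem of Witaszek \cite[Thm.~1.2]{Wit}: a line bundle on a proper $\OO$-scheme is semiample if it is semiample on both fibres.

\begin{prop}\label{hasse}
After enlarging $L$, there are $e\ge1$ and sections $h_w\in H^0(X,\omega^e)$, defined over $L$, with $|h_w-s_w^e|\le|p|$.
\end{prop}

\begin{proof}
Cover $X$ by finitely many affinoids $V'$ with toric charts, each contained in some $V_w$ and trivialising $\omega$. The compositum of $X_\infty$ and the toric tower over $V'$ is affinoid perfectoid. Hence $s_w$ is within $|p|$ of a section of $\omega$ on some finite Kummer \'etale Galois cover of $V'$. The Galois conjugates of that section are also within $|p|$ of $s_w$. Their product is a section $\sigma_{w,V'}$ of some $\omega^e$ on $V'$, with $|\sigma_{w,V'}-s_w^e|\le|p|$. By taking powers and approximating, we may use a common $e$ and assume that everything is defined over $L$.

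By Raynaud's theory there is a normal projective flat model $\mathfrak X$ of $X$ over $\OO$ in whose formal completion each $V'$ comes from an open subset. If $V'\subset V_w$, then $\sigma_{w,V'}$ has norm one at every point. So the sections of $\omega^e$ of norm $\le1$ form a line bundle on the formal completion, which algebraises to a line bundle $\mathfrak L$ on $\mathfrak X$. The $\sigma_{w,V'}$ glue modulo $p$ to sections $\bar\sigma_w$ which generate $\mathfrak L/p$. Thus $\mathfrak L$ is semiample on both fibres, and hence semiample. After passing to a power we have $\mathfrak L=f^*\mathfrak L^*$, where $f:\mathfrak X\to\mathfrak X^*$ is proper, $f_*\OO_{\mathfrak X}=\OO_{\mathfrak X^*}$, and $\mathfrak L^*$ is ample.

Let $p^c$ kill the torsion of $R^1f_*\OO_{\mathfrak X}$. The section $\bar\sigma_w^{p^c}$ lifts canonically modulo $p^{c+1}$. The obstruction to its being a section of $(\mathfrak L^*)^{p^c}/p$ is therefore $p^c$ times a torsion class, so it vanishes. By Serre vanishing a further power lifts to $\mathfrak X^*$, and this lift is $h_w$.
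\end{proof}

The $h_w$ define a morphism $h:X\to\mathbb P$ to a projective space, which factors through a finite map $X^*\to\mathbb P$. The set $V_J$ is the preimage of a standard affinoid of $\mathbb P$, and hence of an affinoid $V_J^*\subset X^*$.

A Hecke correspondence extends to a pair of finite maps of minimal compactifications. The two preimages of $V_J^*$ are quasi-compact opens which agree off the boundary, so they are equal. We assume that the correspondences generating $\TT_0$ are defined over $L$.

\subsection{Sections of classical weight}
Let $W$ be an irreducible algebraic representation of $G'$, with infinitesimal character $\chi_W$. Let $\delta_k^W\in\TT_0[1/p]$ be the image of $\delta_k$ under $t\otimes z\mapsto\chi_W(\check z)t$.

Let $\mathcal F$ be either $\OO_X$ or the cuspidal sheaf $\mathcal E_W\otimes\Omega_X^d$. Its direct image on $X^*$ does not depend on $X$, and Hecke operators act on $\mathcal F(V_J)$ by pullback and trace.

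\begin{lem}\label{weight}
The action of $\TT_0$ on $\mathcal F(V_J)$ is tame. If $\mathcal F=\mathcal E_W\otimes\Omega^d_X$, then $\delta_k^W\to0$ in operator norm on $\mathcal F(V_J)$.
\end{lem}

\begin{proof}
We may work with sections over $L$, since extension of scalars to $C$ changes the norms only up to equivalence. Put $S_b=H^0(X,\mathcal F\otimes\omega^{eb})$ for $b\ge0$, and let $S_b^+$ be its unit ball.

Choose a coherent $\OO$-flat extension $\mathfrak F$ of $h_*\mathcal F$ to $\mathbb P_\OO$. On each of the finitely many $V_J$, the norm defined by $\mathfrak F$ and the supremum norm are Banach norms on a finite module over an affinoid algebra, so they are equivalent. Since $h_w$ has norm one at every point of $V_w$, the same constants compare the two norms for all twists by $\omega^{eb}$, and therefore on all $S_b$.

It follows that $S^+=\bigoplus_bS_b^+$ is a finitely generated graded module over the polynomial ring over $\OO$ on the $h_w$. By \eqref{hecke} and Proposition \ref{hasse}, $\TT_0$ acts on $S^+/p$ by graded module endomorphisms. These form a finite ring. So the action of $\TT_0$ on $\bigoplus_bS_b$ is tame.

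We claim that there is a constant $c$ such that
\begin{equation}\label{bound}
\|t\|_{\mathcal F(V_J)}\le c\sup_{p^r\mid b}\|t\|_{S_b}\qquad\text{for all }t\in\TT_0[1/p]\text{ and }r\ge0.
\end{equation}
We may assume $t\in\TT_0$. Put $h_J=\prod_{w\in J}h_w$ and $s_J=\prod_{w\in J}s_w$. Let $\phi\in\mathcal F(V_J)$ with $|\phi|\le1$. The lattice in $\mathcal F(V_J)$ defined by $\mathfrak F$ is the $p$-adic completion of $\varinjlim_ah_J^{-a}H^0(\mathfrak F(a|J|))$. So for any $r'\ge r$ there are a multiple $a$ of $p^{r'}$ and a section $\psi\in S_{a|J|}$ such that $|\psi|\le c$ on $X$ and $|\psi-h_J^a\phi|\le|p|^{r'}$ on $V_J$. Here $c$ depends only on the comparison of norms. We have $h_J^a\equiv s_J^{ea}\pmod{p^{r'}}$, so \eqref{hecke} gives $|t\psi-h_J^at\phi|\le|p|^{r'}$ on $V_J$. Letting $r'\to\infty$ proves \eqref{bound}.

For a generator $t$ of $\TT_0$, choose a monic $f\in\Z[X]$ with $\|f(t)\|\le|p|$ on all $S_b$. By \eqref{bound}, the powers of $f(t)$ tend to zero on $\mathcal F(V_J)$. This proves tameness.

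Now let $\mathcal F=\mathcal E_W\otimes\Omega^d_X$. Then $\mathcal E_W\otimes\omega^{eb}=\mathcal E_{W_b}$ for an irreducible $W_b$ whose highest weight is an affine function of $b$, with $W_0=W$. The space $S_b$ consists of holomorphic cusp forms. It is a sum of Hecke eigenspaces belonging to representations $\pi\in\mathcal A$ for which $\pi_\infty$ is a holomorphic discrete series with the infinitesimal character of $W_b^*$; see \cite{Har}. By hypothesis, $\delta_k^{W_b}\to0$ on $S_b$.

The convergence is uniform in $b$, because the action on $\bigoplus_bS_b$ is tame and each $\chi_{W_b}(\check z)$ is a polynomial in $b$, hence bounded. For fixed $k$, the norm of $\delta_k^{W}-\delta_k^{W_b}$ on $S_b$ tends to zero as $b\to0$ $p$-adically. Thus \eqref{bound} gives
\[
\|\delta_k^W\|_{\mathcal F(V_J)}\le c\sup_b\|\delta_k^{W_b}\|_{S_b}\longrightarrow0.\qedhere
\]
\end{proof}

\begin{lem}\label{frob}
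There is an integer $c$ such that $\phi^{p^c}$ lifts to $\OO^+_X(V_J)$ for every pro-Kummer-\'etale section $\phi\in H^0(V_J,\Oh^+/p)$.
\end{lem}

\begin{proof}
On an affinoid $V'$ with a toric chart, the eigenspace decomposition of $A_\infty$ shows that $H^1(V',\Oh^+)$ has bounded torsion. Take a finite cover of $V_J$ by such affinoids. As $V_J$ is proper over an affinoid, Kiehl's finiteness theorem implies that the \v{C}ech complex of $\OO_X$ is strict. So $\check H^1(\OO_X^+)$ also has bounded torsion. Hence some $p^c$ kills the torsion of $H^1(V_J,\Oh^+)$.

The section $\phi^{p^c}$ lifts canonically modulo $p^{c+1}$. Its boundary in $H^1(V_J,\Oh^+)$ is therefore $p^c$ times a torsion class, and so is zero.
\end{proof}

\subsection{Cohomology with coefficients in distributions}
Let $\Ih\subset\Oh$ be the ideal of functions vanishing on $D$. Let $j$ denote the inclusion of $Y$ in either compactification. Then $\Ih^+/p^r$ is almost isomorphic to $j_!(\OO_Y^+/p^r)$; see \cite[\S6]{RC2}. We let $K$ act on $\DD$ by left multiplication. Since $X\to X^*$ is proper and is an isomorphism over $Y$,
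\begin{equation}\label{minimal}
R\Gamma(V_J,\DD\wt\Ih)=\Bigl(R\varprojlim_rR\Gamma_{\text{\'et}}\bigl(V_J^*,j_!(\DD^+\otimes_\OO\OO_Y^+/p^r)\bigr)\Bigr)[1/p].
\end{equation}
These are complexes of right modules over $\DD_C=\DD\wt_LC$. Pullback and trace define Hecke operators on the right-hand side, functorially in $J$.

Let $\mathscr Q$ be the quotient of $\DD\wt\Oh$ by $\mathfrak u^0(\DD\wt\Oh)$. Over the integral cell $|s_w|=1$ choose a section $g$ of $\mathcal G\to\Fl$, so that $\mathfrak u^0=\Ad(g)\mathfrak u$. Let $\bar Q$ be opposite to $Q$. The Poincar\'e--Birkhoff--Witt theorem gives
\begin{equation}\label{pbw}
\DD=\DD_m(\mathfrak u)\wt\DD_m(\bar{\mathfrak q}),
\end{equation}
and $\DD_m(\mathfrak u)$ is a Tate algebra in $d$ variables. Applying $\Ad(g)$ to the monomial basis of $\DD_m(\bar{\mathfrak q})$ gives an orthonormal basis of $\mathscr Q$ over the preimage of $V_w$ in $X_\infty$. This basis comes from $\Fl$. It is fixed by $K$ modulo $p$, because $K$ acts trivially modulo $p$ both on $\DD^+$ and on the integral functions on the cell.

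Put $\mathcal M_J=H^0(V_J,\mathscr Q\otimes\omega\wt\Ih)$. With the supremum norm, this is a Banach right $\DD_C$-module.

\begin{prop}\label{conc}
The complex $R\Gamma(V_J,\DD\wt\Ih)$ has cohomology only in degree $d$, where it equals $\mathcal M_J$. The induced Hecke action on $\mathcal M_J$ is given by \eqref{hecke}.
\end{prop}

\begin{proof}
The sheaf $j_!\mathbb F_p$ is Zariski-constructible on the $d$-dimensional affinoid $V_J^*$. By \cite[Thm.~1.4.4]{Zav}, the group $H^i(V_J^*,j_!\mathbb F_p\otimes\OO^+/p)$ is almost zero for $i>d$. As $K$ acts trivially on $\DD^+/p$, d\'evissage gives the same vanishing for each term of the limit in \eqref{minimal}. It also shows that the transition maps are almost surjective in degree $d$. So there is no cohomology in degrees $>d$.

For the other degrees, let $\mathscr F$ be $\DD\wt\Oh$ or $\mathscr Q$. On $V_J$ it has a lattice which is free modulo $p$. Let $V'\subset V_J$ have a toric chart. The decompletion theorem of \cite[\S\S2--3]{RC1} gives, for large $r$,
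\[
\mathscr F(V'_\infty)=A_\infty\wt_{A_r}F_r.
\]
Here $F_r$ is an orthonormalisable Banach $A_r$-module with a locally analytic action of $\Gamma$, and $\operatorname{Lie}\Gamma$ acts by the geometric Sen operator $\theta$.

We have $(\mathscr F\wt\Ih)(V'_\infty)=I_\infty\wt_{A_r}F_r$. Take $r$ large. The part coming from the nontrivial $p^r\Gamma$-eigenspaces of $I_\infty$ is then a sum of $d$ pieces, on each of which $\gamma-1$ is invertible for some $\gamma\in p^r\Gamma$. On the remaining part, the cohomology of $p^r\Gamma$ is Lie algebra cohomology. Hence
\[
H^i(V',\mathscr F\wt\Ih)=H^i\bigl(\theta,(\mathscr F\wt\Ih)(V'_\infty)\bigr)^\Gamma.
\]

By (c), we have $\theta=0$ on $\mathscr Q$, while the Higgs complex of $\DD\wt\Ih$ is the Koszul complex of $\mathfrak u^0$. By \eqref{pbw}, the latter is a resolution of $\mathscr Q\otimes\omega\wt\Ih$ placed in degree $d$, and it is split over $X_\infty$. All these sheaves are acyclic on $V'_\infty$, so the resolution stays exact on sections there.

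Let $\nu$ be the projection to the analytic site. We have shown that $R^i\nu_*(\DD\wt\Ih)=0$ for $i\ne d$, and that the natural maps
\[
R^d\nu_*(\DD\wt\Ih)\longrightarrow R^d\nu_*(\mathscr Q\wt\Ih)\longleftarrow\nu_*(\mathscr Q\wt\Ih)\otimes R^d\nu_*\Oh
\]
are isomorphisms. Since $R^d\nu_*\Oh=\omega$, the first assertion follows. Over $Y$ these maps commute with finite \'etale pullback and trace, which gives the second.
\end{proof}

\begin{lem}\label{tame}
The action of $\TT_0$ on $\mathcal M_J$ is tame.
\end{lem}

\begin{proof}
Let $t\in\TT_0$ be a double coset. By Lemma \ref{weight} there is a monic $f\in\Z[X]$ such that $u=f(t)$ has norm $\le|p|$ on $\OO_X(V_J)$.

Let $\Phi\in\mathcal M_J$ with $|\Phi|\le1$, and fix $w\in J$. Let $\phi$ be a coordinate of $\Phi$ in the basis of $\mathscr Q$ constructed above, tensored with $s_w$. By \eqref{hecke}, the corresponding coordinate of $u\Phi$ is $u\phi$. The function $\phi$ is $K$-invariant modulo $p$. By Lemma \ref{frob}, $\phi^{p^c}\equiv\psi\pmod p$ for some $\psi\in\OO_X^+(V_J)$. As $u$ is a $\Z$-linear combination of operators \eqref{hecke},
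\[
(u\phi)^{p^c}\equiv u(\phi^{p^c})\equiv u\psi\equiv0\pmod p.
\]
Thus $\|u\|\le|p|^{1/p^c}<1$ on $\mathcal M_J$.
\end{proof}

\begin{lem}\label{sep}
Let $C'$ be a complete extension of $C$ and let $y\in\Fl(C')$. Let $\mu\in\DD_{C'}$ satisfy $\mu W\subset\mathfrak u^0_yW_{C'}$ for every irreducible algebraic representation $W$ of $G'$. Then $\mu\in\mathfrak u^0_y\DD_{C'}$.
\end{lem}

\begin{proof}
After conjugating by an integral point of $\mathcal G$, we may assume $\mathfrak u^0_y=\mathfrak u$. By \eqref{pbw} we may assume $\mu\in\DD_m(\bar{\mathfrak q})_{C'}$. Then $\phi\mapsto(\mu\phi)(1)$ is a continuous linear form on the functions on the affinoid group $\exp(p^m\bar{\mathfrak q}^+)$. This form determines $\mu$, as one sees in coordinates of the second kind.

By hypothesis the form kills the algebra $\OO(G')^U$ of regular functions that are left invariant under the unipotent radical $U$ of $Q$. The open cell $U\bar Q$ is the nonvanishing locus of some $f\in\OO(G')^U$ which restricts to a character of $\bar Q$. So $\OO(\bar Q)=\OO(G')^U[1/f]$. On our affinoid, $f\equiv1\pmod p$ and $\OO(\bar Q)$ is dense. Hence $\OO(G')^U$ is dense as well, and $\mu=0$.
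\end{proof}

\begin{prop}\label{local}
The sequence $(\delta_k)$ tends to zero in operator norm on $\mathcal M_J$.
\end{prop}

\begin{proof}
By Lemma \ref{tame} the sequence converges to an operator $\delta_\infty$. Let $W$ be irreducible algebraic and let $v\in W$. The map $\DD\to W$, $\mu\mapsto\mu v$, induces a continuous map
\[
\mathcal M_J\to H^0(V_J,\mathcal E_W\otimes\omega\otimes\Ih)=(\mathcal E_W\otimes\Omega^d_X)(V_J)
\]
which carries $\delta_k$ to $\delta_k^W$. By Lemma \ref{weight} it kills the image of $\delta_\infty$. By Lemma \ref{sep}, applied at each geometric point, these maps are jointly injective. So $\delta_\infty=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shimura}]
Let $P^\bullet$ be the simplicial complex computing $R\Gamma_c(Y,\DD_C)$. It is a bounded complex of finite free right $\DD_C$-modules. Apply the primitive comparison theorem for constructible sheaves \cite[Thm.~3.13]{Sch1} on $X^*$, modulo each power of $p$. It identifies $P^\bullet$ with $R\Gamma(X,\DD\wt\Ih)$ in the derived category of right $\DD_C$-modules, compatibly with Hecke operators.

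By Proposition \ref{conc}, the latter object is represented, again compatibly with Hecke operators, by the \v{C}ech complex $\mathcal M^\bullet$ of the $\mathcal M_J$, shifted by $d$. Choose a quasi-isomorphism $\alpha:P^\bullet\to\mathcal M^\bullet$ realising this identification. Composition with $\alpha$ is a continuous quasi-isomorphism of complexes of Banach spaces
\[
\Hom_{\DD_C}(P^\bullet,P^\bullet)\to\Hom_{\DD_C}(P^\bullet,\mathcal M^\bullet).
\]
By the open mapping theorem it induces a homeomorphism on $H^0$. It sends the class of $\delta_k$ to the class of $\delta_k\circ\alpha$, which tends to zero by Proposition \ref{local}. So the $\delta_k$ are represented by chain endomorphisms of $P^\bullet$ which tend to zero.

For a Banach $\DD$-module $W$, the complex $P^\bullet\otimes_{\DD_C}(W\wt C)$ computes $H_c^*(Y,W\wt C)$. Therefore $\delta_k\xi\to0$ for every class $\xi$ in this group. A continuous $L$-linear retraction $C\to L$ gives the same statement for $W$. Since $m$ was arbitrary, $(\delta_k)$ is null on $H_c^*(Y)$.

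The set $\mathcal A$ is stable under contragredients, so $(\check\delta_k)$ is also null on $H^*_c(Y)$. By Lemma \ref{formal}(i), $(\delta_k)$ is null on $H^*(Y)$.
\end{proof}

\section{Levi subgroups and modular symbols}\label{seclevi}

In this section $G$ is any connected reductive group with $Z(\R)/A(\R)$ compact. Let $\lambda$ be a cocharacter of $G^{\mathrm{der}}$ over $\Q$, with centraliser $M$. It defines a grading of $\operatorname{Lie}G$ and opposite parabolic subgroups $P=MN$ and $\bar P=M\bar N$, where $\mathfrak n$ has positive weights. Choose $K_\infty$ so that its Cartan involution inverts $\lambda$.

We assume that $K^p$ stabilises a graded lattice in $\operatorname{Lie}G$, that $K^p\cap P=(K^p\cap M)(K^p\cap N)$, that the same holds for $\bar P$, and that $K^p\cap M$ is hyperspecial outside $S$. By enlarging $S$ and using principal congruence subgroups, this can be arranged with $K^p\cap M$ as small as we like. Put $K_{M,\infty}=M(\R)\cap Z(\R)^\circ K_\infty^\circ$, and consider the tower
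\[
B=M(\Q)\backslash M(\A)/K_{M,\infty}(K^pK\cap M).
\]

Define $\mathcal S_P:\HH\to\HH_M$ as follows. On $\TT$ it is the unnormalised Satake transform, which sends a double coset with left coset representatives $m_an_a\in P$ to the sum of the cosets of the $m_a$. On $Z(\g)$ it is determined by $z-\mathcal S_P(z)\in\mathfrak nU(\g)$. Thus $\mathcal S_P$ describes the action of $\HH$ on unnormalised inductions from $P$. Comparison with normalised induction gives
\begin{equation}\label{opp}
\mathcal S_{\bar P}(\check\delta)^\vee=\mathcal S_P(\delta).
\end{equation}

\begin{prop}\label{levi}
If $(\delta_k)$ is null on $H_c^*(Y)$, then $(\mathcal S_P(\delta_k))$ is null on $H_c^*(B)$.
\end{prop}

\begin{proof}
Let $E$ be an analytic representation of a compact open subgroup of $M(\Q_p)$. Take $\g^+$ graded, and $m$ so large that $E$ is a module over $\DD_m(\operatorname{Lie}M)$. Let $\mathfrak n$ act on $E$ by zero, and form the completed Verma module
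\[
W=\DD_m(\g)\wt_{\DD_m(\mathfrak p)}E=\DD_m(\bar{\mathfrak n})\wt E.
\]
Take $K$ small, with an Iwahori decomposition. The inclusion $\iota:E\to W$ is $(K\cap P)$-equivariant, and $\check z\circ\iota=\iota\circ\mathcal S_P(z)^\vee$ for $z\in Z(\g)$. It has a continuous $(K\cap M)$-equivariant retraction $r:W\to E$.

Let $Y^P=P(\Q)\backslash P(\A)/K_{M,\infty}(K^pK\cap P)$. The projection $b:Y^P\to B$ is proper, and $M\subset P$ gives a section $\sigma$ of it. The natural map $q:Y^P\to Y_K$ is a covering of a union of components, in general of infinite degree. Define
\[
\beta=q_!\circ\iota\circ b^*:H_c^*(B,E)\to H_c^*(Y_K,W).
\]
By the Iwasawa decomposition outside $S$, the space $Y^P$ is an open and closed subset of $P(\Q)\backslash G(\A)/Z(\R)^\circ K_\infty^\circ K^pK$ which is stable under the Hecke correspondences of $G$. These commute with $q_!$, and they act on the image of $b^*$ through the Satake transform. Hence $\delta\circ\beta=\beta\circ\mathcal S_P(\delta)$ for all $\delta\in\HH$.

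The modular symbol $s=q\circ\sigma:B\to Y_K$ is proper, since $M$ is reductive. We will show that
\begin{equation}\label{retract}
r\circ s^*\circ\beta=\mathrm{id}.
\end{equation}
As $r\circ s^*$ is continuous, this proves the proposition.

A class $\xi\in H^*_c(B,E)$ is supported on a compact set $\Omega$. Translation by $\lambda(a)\in M(\R)$, for $a>0$, is properly homotopic to the identity. So we may regard $\xi$ as supported on $\Omega_a=\Omega\lambda(a)$, with $a$ as large as we wish. By base change, $s^*q_!$ is computed on the fibre product $B\times_{Y_K}Y^P$. This contains $B$ as an open and closed subset, through $(\mathrm{id},\sigma)$, and that subset contributes the identity to \eqref{retract}. It remains to show that, for large $a$, no other point of the fibre product lies over $b^{-1}(\Omega_a)$.

Choose a graded lattice $\g_\Z\subset\operatorname{Lie}G$ whose completion $\widehat\g_\Z$ is stable under $K^pK$. Choose a $K_\infty$-invariant Euclidean norm for which the grading is orthogonal. For $\epsilon>0$ and $g\in G(\A)$, let $\mathfrak s(g)\subset\operatorname{Lie}G$ be the $\Q$-span of the rational vectors $v$ such that
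\[
\Ad(g_f)^{-1}v\in\widehat\g_\Z\qquad\text{and}\qquad\|\Ad(g_\infty)^{-1}v\|\le\epsilon.
\]
Then $\mathfrak s(\gamma g\kappa)=\Ad(\gamma)\mathfrak s(g)$ for $\gamma\in G(\Q)$ and $\kappa\in Z(\R)^\circ K^\circ_\infty K^pK$. If $g\in M(\A)$, the two conditions pass to homogeneous components, so $\mathfrak s(g)$ is graded.

The points of $b^{-1}(\Omega_a)$ have representatives $u=u_0\lambda(a)$, with $u_0$ in a fixed compact subset of $P(\A)$. We claim that $\mathfrak s(u)=\operatorname{Lie}N$ for all such $u$, once $\epsilon$ is small and then $a$ is large. By discreteness and compactness, we can choose $\epsilon$ such that, for every $v\notin\operatorname{Lie}N$ in the lattice attached to $u_0$, the vector $\Ad(u_{0,\infty})^{-1}v$ has norm $>\epsilon$ modulo $\operatorname{Lie}N_\R$. For $a\ge1$, the operator $\Ad\lambda(a)^{-1}$ does not decrease this quotient norm. On $\operatorname{Lie}N_\R$ it tends to zero as $a\to\infty$. This proves the claim.

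A point of the fibre product over such a $u$ is given by an equation $u=\gamma g\kappa$, with $g\in M(\A)$ and $\gamma,\kappa$ as above. Then $\Ad(\gamma^{-1})\operatorname{Lie}N=\mathfrak s(g)$ is graded, so $\lambda$ fixes the point $\gamma^{-1}P$ of $G/P$. At $p$ we have $\gamma^{-1}=g_p\kappa_pu_p^{-1}\in\bar NP$. The only fixed point of $\lambda$ in the big cell $\bar NP/P$ is the origin. Hence $\gamma\in P(\Q)$, and so $\kappa\in P(\A)$. The point therefore lies in $B$, as required.
\end{proof}

\section{Global applications}\label{global}

\subsection{Sen polynomials as limits of Hecke operators}
Let $F$ be a number field, and let $\mathcal P$ be a set of places of $F$ outside $S$ of density one. Suppose given monic polynomials $H_v\in\TT[X]$ of degree $n'$, for $v\in\mathcal P$. We say that a continuous representation $R:\Gal_{F,S}\to\GL_{n'}(\Qpb)$ \emph{matches} $y:\TT\to\overline\Z_p$ if $\det(X-R(\Frob_v))=y(H_v)$ for all $v\in\mathcal P$.

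\begin{lem}\label{sen}
Fix $x:\TT\to\OO$, an embedding $\tau:F\to L$ and an integer $j$. There is an analytic sequence $(t_k)$ with the following property. Whenever $y$ has the same reduction as $x$ and $R$ matches $y$, the limit of $y(t_k)$ is the $j$-th coefficient of $\Sen_\tau(R)$.
\end{lem}

\begin{proof}
All such $R$ have the same residual determinant. Its universal deformation ring $\mathcal R$ is noetherian \cite{Che}. By Chebotarev's theorem, $\mathcal R$ is topologically generated by finitely many coefficients of characteristic polynomials of elements $\Frob_v$ with $v\in\mathcal P$. After subtracting constants we obtain a surjection $\OO[\![T_1,\dots,T_s]\!]\to\mathcal R$ and elements $u_1,\dots,u_s\in\TT$ such that $T_a$ takes the value $y(u_a)$ at $R$.

By the main construction of \cite{PQ}, applied to $\GL_{n'}$, the coefficients of the Sen polynomial of a family of pseudocharacters are rigid analytic functions. The generic fibre of $\mathcal R$ is closed in the open unit polydisc, so the $j$-th coefficient extends to a function $f$ on that polydisc. Extend $f$ by zero to the other residue polydiscs of the closed unit polydisc.

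Choose a cofinal decreasing sequence $(I_k)$ of ideals of finite index in $\OO[T]=\OO[T_1,\dots,T_s]$. The affinoid $\{|I_k|\le|p|\}$ is a finite disjoint union of affinoids, each lying in one residue polydisc. So $f$ defines an element of its ring of functions $\OO[T][I_k/p]^\wedge[1/p]$. Choose $f_k\in L[T]$ congruent to this element modulo $p^k$. Then $t_k=f_k(u_1,\dots,u_s)$ has the required properties.
\end{proof}

Now let $G$ be of Hermitian type. The members of $\mathcal A$ are cohomological, so the $x_\pi$ have only finitely many reductions \cite[\S9.3]{DPS}. Given $x$, choose $e_x\in\TT$ which maps to $1$ under the reduction of $x$ and to $0$ under each of the other reductions. Suppose that $(t_k)$ is analytic, that $z\in Z(\g)$, and that $x_\pi(t_k)\to\chi_\pi(z)$ for all $\pi\in\mathcal A_x$. Then
\begin{equation}\label{delta}
\delta_k=e_x^{k!}(t_k-z)
\end{equation}
satisfies the hypothesis of Theorem \ref{shimura}. Since $x(e_x^{k!})\to1$, Lemma \ref{formal} gives
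\begin{equation}\label{limit}
zv=\bigl(\lim_kx(t_k)\bigr)v\qquad\text{for all }v\in\Ht^i[x]^{\la},
\end{equation}
and likewise with compact supports.

\subsection{Groups of Hermitian type}

\begin{proof}[Proof of Theorem \ref{mainSh}]
Let $F/\Q$ be the Galois extension cut out by the action on the based root datum of $G$. It is unramified outside $S$. Fix $\tau:F\to L$. Let $\widehat G^T$ be the identity component of the $C$-group, and let $r$ be an algebraic representation of it over $\Z$.

For each place $v$ above a prime $\ell\notin S$ that splits in $F$, the integral Satake isomorphism recalled in \cite[\S9.13]{DPS} provides a polynomial $H_v\in\TT[X]$. With these polynomials, $r\circ\rho|_{\Gal_F}$ matches $y$ whenever $\rho$ is associated with $y$.

Let $z\in Z(\g)$. By definition, $\zeta_\rho^C(z)$ is the value, at the $\tau$-component of the Sen operator of $\rho$, of a fixed invariant polynomial on $\operatorname{Lie}\widehat G^T$. The ring of such polynomials is generated by the coefficients of characteristic polynomials in algebraic representations; see the proof of \cite[Lem.~5.6]{DPS}. So $\zeta^C_\rho(z)$ is a fixed polynomial in the coefficients of finitely many $\Sen_\tau(r\circ\rho|_{\Gal_F})$.

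By Lemma \ref{sen} there is an analytic sequence $(t_k)$ such that $y(t_k)\to\zeta^C_\rho(z)$ whenever $y$ has the same reduction as $x$ and $\rho$ is associated with $y$. By hypothesis, $x_\pi(t_k)\to\chi_\pi(z)$ for all $\pi\in\mathcal A_x$. Both assertions now follow from \eqref{limit}.
\end{proof}

\subsection{Symplectic and unitary groups}\label{classical}
We consider two cases. In the first, $G=\Res_{F/\Q}\mathrm{Sp}_{2n}$ with $F$ totally real, and $n'=2n+1$. In the second, $G$ is the restriction of scalars of a unitary group in $n'$ variables for a CM extension $F/F^+$, not totally definite.

Let $\mathcal P$ be the set of places of $F$ outside $S$, which in the unitary case we require to be split over $F^+$. Define $H_v\in\TT[X]$ and $\Delta_\tau^G\in Z(\g)[X]$ by their values
\[
\det\bigl(X-q_v^{(n'-1)/2}c_v\bigr)\qquad\text{and}\qquad\det\bigl(X-\lambda_\tau+\tfrac{n'-1}2\bigr).
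\]
Here $c_v$ is the Satake parameter and $\lambda_\tau$ is the Harish-Chandra parameter, both taken in the standard representation. The coefficients of the $\Delta^G_\tau$ generate $Z(\g)$. Our automorphic input is the following statement.

\medskip
\noindent(Aut) \emph{For every $\pi\in\mathcal A$ there is a representation $R_\pi$ matching $x_\pi$, with $\Sen_\tau(R_\pi)=\chi_\pi(\Delta_\tau^G)$ for all $\tau$.}
\medskip

For the quasi-split group $\mathrm U(n,n)$, when $F$ contains an imaginary quadratic field, this is \cite[Thm.~2.3.3]{ACC}. In general it follows from the transfer to $\GL_{n'}$ \cite{Art,Mok,Shi} and \cite[Thm.~2.1.1]{BLGGT}; see \cite[\S V.1]{Sch2} and \cite{Shi}. That transfer rests on the twisted weighted fundamental lemma.

Lemma \ref{sen} and \eqref{limit} now give Conjecture \ref{conj} for these groups, in the following form.

\begin{cor}\label{corclass}
Grant \textup{(Aut)}. For all $x$ and $i$, the algebra $Z(\g)$ acts on $\Ht^i[x]^{\la}$ through a character. If $R$ matches $x$, then $\Delta_\tau^G$ acts as $\Sen_\tau(R)$.\qed
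\end{cor}

\subsection{General linear groups}

\begin{proof}[Proof of Theorem \ref{mainGL}]
Write $M=\Res_{F/\Q}\GL_n$, and let $Y^M$ be its tower of locally symmetric spaces. Let $G$ be the restriction of scalars of $\mathrm{Sp}_{2n}$ if $F$ is totally real, and of the quasi-split $\mathrm U(n,n)$ if $F$ is CM. Thus $n'$ is $2n+1$ or $2n$ respectively. Identify $M$ with the Levi subgroup of the Siegel parabolic $P$, in such a way that the modulus character is $|\det|^{n-n'}$. Let $c$ denote complex conjugation on $F$, which is trivial in the totally real case.

Let $v\in\Ht^i[x]^{\la}$ be a class for $M$. Pullback to a smaller tame level is injective. So we may shrink the tame level and enlarge $S$, and in particular we may assume that we are in the setting of section \ref{seclevi}.

\emph{Step 1: transfer of relations.} Let $\widetilde B\to B$ be the covering obtained by replacing $K_{M,\infty}$ with its identity component. Its group is $\Sigma=\pi_0(M(\R))$, which is trivial if $F$ is CM. The manifold $\widetilde B$ has an orientation compatible with Hecke correspondences, and $\Sigma$ acts on this orientation through a character $\varepsilon$.

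Let $(\delta_k)$ satisfy the hypothesis of Theorem \ref{shimura} for $G$. Then so does $(\check\delta_k)$. By that theorem and Proposition \ref{levi} applied to $\bar P$, the sequence $(\mathcal S_{\bar P}(\check\delta_k))$ is null on $H^*_c(B)=H^*_c(\widetilde B)^\Sigma$. By \eqref{opp} and the proof of Lemma \ref{formal}(i), the sequence $(\mathcal S_P(\delta_k))$ is null on the $\varepsilon$-eigenspace of $H^*(\widetilde B)$.

The pullback $H^*(Y^M,W)\to H^*(\widetilde B,W)$ is equivariant for $\HH_M$ and $\Sigma$, and it has a continuous left inverse. Indeed, on each component it is inflation from $\Gamma/\Lambda$ to a neat arithmetic group $\Gamma$, where $\Lambda=\Gamma\cap F^\times$. The group $\Gamma\cap\mathrm{SL}_n(F)$ embeds in $\Gamma/\Lambda$ with finite index, so restriction to it followed by the normalised transfer is a left inverse.

The proof of Lemma \ref{formal}(ii) now shows that $\mathcal S_P(\delta_k)v\to0$ weakly, provided that $\Sigma$ acts on $v$ by $\varepsilon$.

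\emph{Step 2: twisting.} Let $\psi:F^\times\backslash\A_F^\times\to\OO^\times$ be a continuous character such that $\psi\circ\det$ is trivial on the tame level. Multiplication by $\psi\circ\det$ is an automorphism of $\Ht^i$. It sends $v$ to a locally analytic eigenvector with Galois representation $\rho\otimes\psi$.

We may assume that $v$ is an eigenvector for $\Sigma$. There are quadratic characters $\psi$ with arbitrary signs at the real places, and twisting by them changes neither the action of the Lie algebra nor the Sen polynomials. So we may assume that $\Sigma$ acts on $v$ by $\varepsilon$. This remains true after twisting by $\chi_{\mathrm{cyc}}^s$ with $s\in2\Z$. Such a twist replaces $X$ by $X-s$, both in the action of $\Delta_\tau(X)$ and in $a_\tau(X)=\Sen_\tau(\rho)(X)$.

\emph{Step 3: comparison of polynomials.} Unnormalised induction from $P$ is normalised induction of the twist by $|\det|^{(n'-n)/2}$. It follows that $y=x\circ\mathcal S_P$ is matched by
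\[
R=\rho\oplus\rho^{c,\vee}(1-n')\oplus\Qpb(-n)^{\oplus(n'-2n)},
\]
and that
\[
\mathcal S_P(\Delta_\tau^G)(X)=(-1)^n\Delta_\tau(X)\,\Delta_{\tau c}(1-n'-X)\,(X+n)^{n'-2n}.
\]
The polynomial $\Sen_\tau(R)$ is given by the same expression, with $a$ in place of $\Delta$.

Let $z$ be the $j$-th coefficient of $\Delta_\tau^G$, and take $(t_k)$ from Lemma \ref{sen} applied to $y$. By (Aut), the sequence \eqref{delta}, formed with $e_y$, satisfies the hypothesis of Theorem \ref{shimura}. Step 1 gives $\mathcal S_P(z)v=(\lim_ky(t_k))v$, and this limit is the $j$-th coefficient of $\Sen_\tau(R)$. Hence $\mathcal S_P(\Delta_\tau^G)v=\Sen_\tau(R)v$.

Apply this to each twist of $v$ by $\chi_{\mathrm{cyc}}^s$. We obtain, for all $s\in2\Z$,
\[
\Delta_\tau(X-s)\,\Delta_{\tau c}(1-n'-X-s)\,v=a_\tau(X-s)\,a_{\tau c}(1-n'-X-s)\,v.
\]
Both sides are polynomials in $X$ and $s$. Therefore
\[
\Delta_\tau(X_1)\Delta_{\tau c}(X_2)v=a_\tau(X_1)a_{\tau c}(X_2)v
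\]
for independent variables $X_1$ and $X_2$. Comparing the coefficients of $X_2^n$ gives $\Delta_\tau(X_1)v=a_\tau(X_1)v$.
\end{proof}

\end{document}
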